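\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pp}{\par\medskip\refstepcounter{theorem}\noindent{\bf(\thetheorem)}\ }
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\FL}{FL}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\GL}{GL}
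\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{The Regular Representation in the Frobenius Direct Images of a Strongly $F$-Regular Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hashimoto and Symonds showed that the normalized Frobenius direct images of a ring of invariants converge to the module attached to the regular representation. We find a regular representation in the Frobenius direct images of every strongly $F$-regular singularity, together with a linearly reductive cover that realizes it. We deduce that such a singularity has a finite cover on which all finite torsors extend across closed sets of codimension at least two. Carvajal-Rojas had proved this for group schemes with solvable identity component. As a second application, we answer the crepant part of a problem of Toda and Yasuda for strongly $F$-regular rings: the endomorphism rings of the high Frobenius direct images are noncommutative crepant resolutions exactly for linearly reductive quotient singularities.
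\end{abstract}

\section{Introduction}

\pp
Strongly $F$-regular singularities are the counterpart in characteristic $p$ of Kawamata log terminal singularities. The latter have finite local fundamental groups \cite{Braun}. For a strictly Henselian strongly $F$-regular ring $R$, Carvajal-Rojas, Schwede and Tucker \cite{CST} proved that the \'etale fundamental group of the regular locus has order at most $1/s(R)$, where $s(R)$ is the $F$-signature.

In characteristic $p$ one must also consider torsors under non-reduced finite group schemes. Call an open subset \emph{big} if its complement has codimension at least two. Carvajal-Rojas \cite{CR} constructed a finite strongly $F$-regular cover of $R$ over which every $G$-torsor on a big open subset extends, provided that the identity component of $G$ is solvable. The general case includes the Frobenius kernels of simple algebraic groups and the group schemes attached to Lie algebras of Cartan type. It was left open there, and we know of no later solution. We settle it in this paper.

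\pp
Our starting point is the work of Hashimoto and Symonds \cite{HS}. They study the Frobenius direct images ${}^eR$ as modules, through the \emph{Frobenius limit}
\[
\FL(R)=\lim_{e\to\infty}\frac{[{}^eR]}{p^{e\dim R}}
\]
in the real Grothendieck group for direct sums (we take the ground field to be algebraically closed). If a finite group $G$ acts faithfully and linearly on a polynomial ring $B$, they prove that $\FL(B^G)=[B]/|G|$. The reason is that the regular representation takes over in the limit, and $B\cong(B\otimes_k kG)^G$. See \cite{HK} for finite group schemes.

We use this idea in the opposite direction. No group is given. We locate a part of the limit that behaves like a regular representation, and then construct the group.

\pp
Let $k$ be an algebraically closed field of characteristic $p>0$. A \emph{germ} is an $F$-finite Henselian Noetherian local $k$-algebra with residue field $k$ that is a normal domain. For a reflexive module $N$, let $N^{(e)}$ be the reflexive hull of its $e$th Frobenius pullback. Following Dao and Se \cite{DS}, we say that $N$ has \emph{finite $F$-type} if the modules $N^{(e)}$ fall into finitely many isomorphism classes. Write $({}^eR)_f$ for the largest direct summand of ${}^eR$ of finite $F$-type.

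\begin{theorem*}[(\ref{main.thm})]
Let $R$ be a strongly $F$-regular germ of dimension $d$. There are a finite linearly reductive group scheme $\G$ and a strongly $F$-regular germ $S$ with an action of $\G$, such that $S^{\G}=R$, the map $\Spec S\to\Spec R$ is a $\G$-torsor over a big open subset, and $s(S)=|\G|\,s(R)$. Moreover,
\[
\lim_{e\to\infty}\frac{[({}^eR)_f]}{p^{de}}=s(R)\,[S].
\]
If a reflexive $R$-module becomes free, after taking reflexive hulls, on some finite cover of $R$, then it does so on $S$.
\end{theorem*}

This gives the general form of Carvajal-Rojas's theorem.

\begin{theorem*}[(\ref{torsor.thm})]
Every strongly $F$-regular germ $R$ has a finite extension $R\subset R^\star$ of degree at most $1/s(R)$, with $R^\star$ a strongly $F$-regular germ, that has the following property. For every finite group scheme $G$ over $k$, every $G$-torsor over a big open subset of $\Spec R^\star$ extends to $\Spec R^\star$.
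\end{theorem*}

The step that removes the solvability hypothesis is Theorem~\ref{rankone.thm}. It says that over an $F$-pure germ, a reflexive module with a free Frobenius pullback is a direct sum of modules of rank one.

\pp
The second application concerns the rings of differential operators $\End_R({}^eR)$. Toda and Yasuda \cite[Problem~1.5]{TY} asked when these are noncommutative resolutions, and when they are crepant in the sense of \cite{VdB}. For large $e$ they are crepant resolutions for tame quotient singularities \cite{TY}, and Liedtke and Yasuda \cite{LY} treat linearly reductive quotients. In the other direction, Dao \cite{Dao} found obstructions for complete intersections, and Faber, Muller and Smith \cite{FMS} showed that a toric ring must be simplicial. We prove the converse for all strongly $F$-regular rings.

\begin{theorem*}[(\ref{nccr.thm})]
For a complete strongly $F$-regular germ $R$, the following are equivalent.
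\begin{enumerate}
\item[\bf 1] $R$ is a linearly reductive quotient singularity.
\item[\bf 2] $\End_R({}^eR)$ is a noncommutative crepant resolution for all large $e$.
\item[\bf 3] $\End_R({}^eR)$ is a Cohen--Macaulay $R$-module for one $e>e_0$, where $e_0$ is the constant of {\rm(\ref{facts.par})}.
\end{enumerate}
\end{theorem*}

Strong $F$-regularity cannot be dropped here (Example~\ref{D4.ex}). We do not classify the examples that lack it, and we do not treat the non-crepant part of the problem.

\pp
Several ingredients come from earlier work. The use of the projection formula to compare modules of finite $F$-type with summands of ${}^eR$ appears in \cite{DS}, and for divisors in \cite{Polstra, Martin}. The rank one case of the bound in Proposition~\ref{limit.prop} is the theorem of \cite{Martin}. Lemma~\ref{trace.lem} adapts a lemma of Benson and Carlson \cite{BC}, and Lemma~\ref{transform.lem} is the transformation rule of \cite{CST, CR}. The proof of Theorem~\ref{rankone.thm} combines Nori's Tannakian method \cite{Nori} with the quotient of a tensor category by its negligible morphisms, as in \cite{AK}.

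Section~\ref{prelim.sec} sets up the calculus of reflexive modules. Section~\ref{trivial.sec} treats modules trivialized by Frobenius. In section~\ref{main.sec} we construct $S$ and compute the limit, and section~\ref{appl.sec} contains the two applications.

\section{Reflexive modules and Frobenius direct images}\label{prelim.sec}

\pp
Throughout, $(R,\fm)$ is a germ of dimension $d$ with field of fractions $K$. It is excellent, and ${}^eR$ has rank $p^{de}$ \cite{Kunz}. Modules are finitely generated, and Cohen--Macaulay means maximal Cohen--Macaulay.

Since $R$ is Henselian, the Krull--Schmidt theorem holds. If $N$ is indecomposable, then $\End_R N$ is local with residue field $k$, and we write $\bar u\in k$ for the residue class of an endomorphism $u$. Let $\mult_N M$ be the multiplicity of $N$ as a direct summand of $M$, and put $\frk M=\mult_R M$. We write $\add M$ for the class of summands of finite direct sums of copies of $M$. It contains only finitely many isomorphism classes of any given rank when $M$ is torsion-free.

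A \emph{cover} of $R$ is a module-finite extension $R\subset B$ with $B$ a normal domain. Then $B$ is a germ, and the preimage of a big open subset is big. The normalization of $R$ in a finite extension of $K$ is a cover.

\pp
A reflexive module is locally free on some big open subset $U$ of the regular locus, and is the module of sections over $U$ of the resulting vector bundle. Conversely, the sections of a vector bundle on a big open subset form a reflexive module. So natural isomorphisms between vector bundles give isomorphisms between reflexive modules.

For reflexive $M$ and $N$, put $M\cdot N=(M\otimes_R N)^{**}$. With this product the reflexive modules form a rigid symmetric monoidal category, and $\Hom_R(N,M)\cong N^*\cdot M$. The dual of $\Hom_R(N,M)$ is $\Hom_R(M,N)$, through the pairing $(f,g)\mapsto\tr(gf)$. The trace is computed over $K$ and lies in $R$ by normality.

If $B$ is a cover, then $B\cdot N$ is the reflexive hull of the $B$-module $B\otimes_R N$. If $R\to B$ splits, then $N$ is a direct summand of the $R$-module $B\cdot N$.

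\pp
Let ${}^eM$ be the direct image of $M$ under the $e$th power of Frobenius. It has the same depth as $M$, and it is reflexive if $M$ is. The operation $N\mapsto N^{(e)}=(F^{e*}N)^{**}$ preserves ranks. It commutes with direct sums, duals, products and base change to covers. For reflexive $M$ and $N$, the projection formula reads
\begin{equation}\label{proj.eq}
N\cdot{}^eM\cong{}^e(N^{(e)}\cdot M).
\end{equation}
If $R$ is $F$-pure, then ${}^bR$ is a direct summand of ${}^eR$ for $b\le e$.

\pp\label{facts.par}
The $F$-signature is $s(R)=\lim_{e}p^{-de}\frk({}^eR)\le 1$. We use the following published results.
\begin{enumerate}
\item[\bf 1] For every $R$-module $M$, we have $\lim_e p^{-de}\frk({}^eM)=s(R)\rank M$ \cite[Theorem~4.11]{Tucker}.
\item[\bf 2] A reduced $F$-finite local ring has positive $F$-signature if and only if it is strongly $F$-regular \cite{AL}. Such a ring has $F$-signature $1$ if and only if it is regular \cite{HL}.
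\item[\bf 3] A strongly $F$-regular local ring is an $F$-pure Cohen--Macaulay normal domain, and it is a direct summand of every module-finite extension \cite{HH, HH2}.
\item[\bf 4] If $R$ is strongly $F$-regular, there is an integer $e_0\ge1$ such that $\frk({}^{e_0}M)>0$ for every nonzero Cohen--Macaulay module $M$ \cite{Polstra}.
\end{enumerate}

\begin{lemma}\label{trace.lem}
Let $N$ be an indecomposable reflexive module of rank $r$.
\begin{enumerate}
\item[\bf 1] For $u\in\End_RN$, we have $\tr u\equiv r\bar u \pmod{\fm}$.
\item[\bf 2] For reflexive $M$, the number $\frk(N^*\cdot M)$ is $\mult_NM$ if $p\nmid r$, and is $0$ if $p\mid r$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1}. Write $u=\bar u+v$ with $v$ in the radical. For large $n$ we have $v^{p^n}\in\fm\End_RN$. Hence $(\tr v)^{p^n}=\tr(v^{p^n})\in\fm$.

{\bf 2}. The number $\mult_NM$ is the rank of the $k$-bilinear pairing
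\[
\Hom_R(N,M)\times\Hom_R(M,N)\to k,\qquad (f,g)\mapsto\overline{gf}.
\]
Indeed, both numbers are additive in $M$, and they agree when $M$ is indecomposable. In particular, $\frk X$ is the rank of the pairing $X\times X^*\to k$. For $X=\Hom_R(N,M)$ this pairing sends $(f,g)$ to the residue class of $\tr(gf)$. By {\bf 1}, it is $r$ times the displayed one.
\end{proof}

\begin{lemma}\label{transform.lem}
Let $R\subset S$ be a module-finite extension, where $(S,\fn)$ is a local ring. Suppose that $\Hom_R(S,R)$ is a free $S$-module on one generator $\tau$, that $\tau(\fn)\subset\fm$, and that $\tau(1)$ is a unit.
\begin{enumerate}
\item[\bf 1] For every $S$-module $M$, the free ranks $\frk_SM$ and $\frk_RM$ are equal.
\item[\bf 2] If $R$ is strongly $F$-regular, then $S$ is a strongly $F$-regular germ, and $s(S)=s(R)\rank_RS$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1}. The number $\frk_SM$ is the codimension over $k$ of the set of $x\in M$ that are sent into $\fn$ by all $\varphi\in\Hom_S(M,S)$. The same description holds over $R$. By adjunction, the $R$-linear maps $M\to R$ are exactly the maps $\tau\varphi$. If $\varphi(x)\in\fn$ for all $\varphi$, then $\tau\varphi(x)\in\fm$ for all $\varphi$. If $u=\varphi(x)$ is a unit, then $\tau(u^{-1}\varphi(x))=\tau(1)$ is a unit. So the two sets coincide.

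{\bf 2}. Apply {\bf 1} to $M={}^eS$ and use (\ref{facts.par}), {\bf 1}. This gives $s(S)=s(R)\rank_RS>0$. In particular $S$ is $F$-split, and hence reduced. Now apply (\ref{facts.par}), {\bf 2} and {\bf 3}.
\end{proof}

\section{Modules trivialized by Frobenius}\label{trivial.sec}

\pp
In this section $R$ is an $F$-pure germ. Fix $q=p^h$, put $B=R^{1/q}$, and choose an $R$-linear map $\rho:B\to R$ with $\rho(1)=1$.

Let $\T$ be the category of reflexive modules $N$ for which $N^{(h)}$ is free. Equivalently, $B\cdot N$ is a free $B$-module. This category is closed under direct sums, summands, duals and products. Each $N\in\T$ is a summand of $B\cdot N$, and so lies in $\add_R B$. Thus $\T$ has only finitely many indecomposable objects up to isomorphism.

For $N\in\T$, put
\[
\omega(N)=(B\cdot N)\otimes_B k.
\]
Then $\omega$ is a $k$-linear symmetric monoidal functor from $\T$ to vector spaces, and $\dim_k\omega(N)=\rank N$.

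\begin{lemma}\label{schur.lem}
Let $f:N\to N'$ be a morphism between indecomposable objects of $\T$. Then $\omega(f)\ne0$ if and only if $f$ is an isomorphism.
\end{lemma}

\begin{proof}
Only one direction needs proof. Suppose that $\omega(f)\neq 0$. Then the map $f_B:B\cdot N\to B\cdot N'$ of free $B$-modules has a unit among its matrix entries. So there is a $B$-linear map $g_B:B\cdot N'\to B\cdot N$ with $\tr_B(g_Bf_B)=1$.

View $g_B$ as an element of $B\cdot\Hom_R(N',N)$, and let $g\in\Hom_R(N',N)$ be its image under the map induced by $\rho$. Over $K$ we can write $g_B=\sum_i b_i\otimes g_i$ with $b_i\in B$ and $g_i\in K\otimes_R\Hom_R(N',N)$. Then $g=\sum_i\rho(b_i)g_i$, and
\[
\tr(gf)=\sum_i\rho(b_i)\tr(g_if)=\rho(\tr_B(g_Bf_B))=1.
\]
By Lemma~\ref{trace.lem}, {\bf 1}, the endomorphism $gf$ is invertible. So $f$ is a split monomorphism. As $N'$ is indecomposable, $f$ is an isomorphism.
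\end{proof}

\pp\label{tannaka.par}
Let $\overline\T$ be the category obtained from $\T$ by factoring out the morphisms killed by $\omega$. These morphisms form a tensor ideal, so $\overline\T$ is a rigid symmetric monoidal $k$-linear category.

By Lemma~\ref{schur.lem}, an indecomposable object of $\T$ has endomorphism ring $k$ in $\overline\T$, and there are no nonzero morphisms in $\overline\T$ between non-isomorphic indecomposables. Hence $\overline\T$ is a semisimple abelian category whose simple objects are the indecomposables of $\T$. The functor $\omega$ is faithful on $\overline\T$ by construction, and it is exact by semisimplicity.

By Tannaka duality \cite[Theorem~2.11]{DM}, $\omega$ identifies $\overline\T$ with the category of finite dimensional representations of the affine group scheme $\Gamma$ of tensor automorphisms of $\omega$. This group scheme is linearly reductive. It is finite, because $\overline\T$ is semisimple with finitely many simple objects \cite[Proposition~2.20]{DM}.

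\begin{lemma}\label{connected.lem}
The group $\Gamma(k)$ is trivial.
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma(k)$ and $N\in\T$, and put $V=\omega(N)$. Let $Y=(\Sym^qN)^{**}$. Then $B\cdot Y\cong\Sym^q_B(B\cdot N)$, so $Y\in\T$ and $\omega(Y)=\Sym^qV$.

The multiplication map from the $q$-fold product $N\cdots N$ to $Y$ is a morphism of $\T$. The functor $\omega$ takes it to the natural surjection $V^{\otimes q}\to\Sym^qV$. So $\gamma$ acts on $\omega(Y)$ by the $q$th symmetric power of its action on $V$.

There is also a morphism $\iota:N^{(h)}\to Y$ induced by $1\otimes x\mapsto x^q$. For vector bundles this map commutes with base change. Hence, over $B$, it becomes the corresponding map for the free module $B\cdot N$. It follows that the image of $\omega(\iota)$ is $\{v^q\mid v\in V\}$.

Since $N^{(h)}$ is free, it is a direct sum of copies of the unit object, and $\gamma$ acts trivially on $\omega(N^{(h)})$. Therefore $(\gamma v)^q=v^q$ in the polynomial ring $\Sym V$ for all $v\in V$. This gives $\gamma v=v$.
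\end{proof}

\begin{theorem}\label{rankone.thm}
Let $R$ be an $F$-pure germ, and let $N$ be a reflexive module such that $N^{(h)}$ is free. Then $N$ is a direct sum of reflexive modules of rank one whose classes in $\Cl(R)$ are killed by $p^h$.
\end{theorem}

\begin{proof}
By (\ref{tannaka.par}) and Lemma~\ref{connected.lem}, $\Gamma$ is finite, connected and linearly reductive. By Nagata's theorem \cite[IV, \S3, 3.6]{DG}, such a group scheme over an algebraically closed field of characteristic $p$ is diagonalizable. So its simple representations have dimension one. This means that the indecomposable objects of $\T$ have rank one. Finally, $R(D)^{(h)}\cong R(p^hD)$ for any Weil divisor $D$.
\end{proof}

\section{The regular representation in the Frobenius limit}\label{main.sec}

\pp
In this section $R$ is a strongly $F$-regular germ. The reflexive modules of finite $F$-type are closed under direct sums, summands, duals, products, Frobenius pullback and base change to covers.

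As in \cite{HS}, we regard $[M]$ as an element of the real vector space with basis the isomorphism classes of indecomposable modules. That space carries a norm for which the functions $\mult_N$ are continuous. The sequences that we show to converge all lie in a finite dimensional subspace, so the choice of norm plays no role.

\begin{lemma}\label{cover.lem}
Let $N$ be reflexive. If $B\cdot N$ is $B$-free for some cover $B$, then $N$ has finite $F$-type.
\end{lemma}

\begin{proof}
Let $r=\rank N$. For every $e$ we have $B\cdot N^{(e)}\cong(B\cdot N)^{(e)}\cong B^r$. Since $R\to B$ splits, $N^{(e)}$ is a direct summand of the $R$-module $B^r$. There are only finitely many such summands up to isomorphism.
\end{proof}

In the regular representation of a linearly reductive group, each simple module occurs as often as its dimension. The next result shows that the Frobenius direct images have the same property in the limit.

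\begin{proposition}\label{limit.prop}
Let $N$ be an indecomposable module of finite $F$-type and of rank $r$. Then $p\nmid r$, and
\[
\lim_{e\to\infty}\frac{\mult_N({}^eR)}{p^{de}}=r\,s(R).
\]
Up to isomorphism there are only finitely many such modules $R=N_0,N_1,\ldots,N_n$, and their ranks $r_i$ satisfy $\sum_i r_i^2\le1/s(R)$.
\end{proposition}

\begin{proof}
By \eqref{proj.eq}, we have $N^*\cdot{}^eR\cong{}^e((N^*)^{(e)})$. The modules $(N^*)^{(e)}$ have rank $r$ and lie in finitely many isomorphism classes. Applying (\ref{facts.par}), {\bf 1} to each class, we get
\[
\lim_{e\to\infty}\frac{\frk(N^*\cdot{}^eR)}{p^{de}}=r\,s(R)>0.
\]
The first two assertions now follow from Lemma~\ref{trace.lem}, {\bf 2}.

For any finite family of pairwise non-isomorphic indecomposable modules $N_i$ of finite $F$-type, comparing ranks gives $\sum_i r_i\mult_{N_i}({}^eR)\le p^{de}$. Dividing by $p^{de}$ and passing to the limit gives $s(R)\sum_ir_i^2\le1$.
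\end{proof}

\pp\label{etale.par}
We construct $S$ in two steps. The first is due to \cite{CST}, and we recall the argument.

A cover is \emph{quasi-\'etale} if it is \'etale over a big open subset. Let $B$ be a quasi-\'etale Galois cover with group $H$. The trace $\Tr$ freely generates $\Hom_R(B,R)$ over $B$, because it does so over a big open subset. Also $\Tr(\fm_B)\subset\fm$. Since $R\to B$ splits, $\Tr(b)=1$ for some $b\in B=k+\fm_B$. Hence $\Tr(1)=|H|$ is a unit, that is, $p\nmid|H|$. By Lemma~\ref{transform.lem}, $B$ is strongly $F$-regular and $|H|\,s(R)=s(B)\le1$.

Quasi-\'etale Galois covers are closed under taking composita, and their degrees are bounded. So there is a largest one. From now on we denote it by $(R',\fm')$, its field of fractions by $K'$, and its Galois group by $H$. The Galois closure over $R$ of a quasi-\'etale cover of $R'$ is quasi-\'etale over $R$. Thus $R'$ has no nontrivial quasi-\'etale cover.

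Let $C$ be the torsion subgroup of $\Cl(R')$.

\begin{lemma}\label{simply.lem}
The group $C$ is a finite $p$-group. Every $R'$-module of finite $F$-type is a direct sum of reflexive modules of rank one with classes in $C$.
\end{lemma}

\begin{proof}
Let $N$ be an $R'$-module of finite $F$-type, and choose $a<b$ with $N^{(a)}\cong N^{(b)}$. Let $E$ be the vector bundle defined by $N^{(a)}$ on a connected big open subset $U$. Then $(F^{b-a})^*E\cong E$. By the theorem of Lange and Stuhler \cite[Satz~1.4]{LS}, such a bundle is trivialized by a finite \'etale covering of $U$. (The frames fixed by the isomorphism form a torsor under $\GL_r(\mathbb F_{p^{b-a}})$, where $r=\rank N$.) By (\ref{etale.par}), every connected finite \'etale covering of $U$ is trivial. So $N^{(a)}$ is free.

By Theorem~\ref{rankone.thm}, $N$ is a direct sum of modules of rank one whose classes have $p$-power order. The module of rank one attached to an element of $C$ has finite $F$-type. Hence $C$ is a $p$-group, and it is finite by Proposition~\ref{limit.prop} applied to $R'$.
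\end{proof}

\pp\label{S.par}
The second step is a $C$-graded algebra over $R'$, which we must choose compatibly with $H$.

Let $L$ be the perfect closure of $K'$. The action of $H$ extends uniquely to $L$, and the divisor map extends to $\dv:L^\times\to\Div(R')\otimes\mathbb Z[1/p]$. Put
\[
E=\{x\in L^\times\mid \dv x\in\Div(R')\},\qquad W=\{x\in L^\times\mid\dv x=0\}.
\]
Since $C$ consists of the classes of $p$-power order, the map $x\mapsto[\dv x]$ gives an $H$-equivariant exact sequence
\[
1\to W/R'^\times\to E/K'^\times\to C\to0 .
\]
All three terms are $p$-primary torsion groups. The first is $p$-divisible, hence divisible, so the sequence of abelian groups splits. As $p\nmid|H|$, averaging over $H$ gives an $H$-equivariant homomorphic section $\sigma:C\to E/K'^\times$.

For $\gamma\in C$, regard $\sigma(\gamma)$ as a coset of $K'^\times$ in $L^\times$, and put
\[
S_\gamma=\{0\}\cup\{x\in\sigma(\gamma)\mid\dv x\ge0\}.
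\]
This is a reflexive $R'$-module of rank one and of class $\gamma$, and $S_0=R'$. Multiplication in $L$ induces isomorphisms $S_\gamma\cdot S_\delta\cong S_{\gamma+\delta}$, and $h(S_\gamma)=S_{h\gamma}$ for $h\in H$. So the external direct sum
\[
S=\bigoplus_{\gamma\in C}S_\gamma
\]
is a commutative $C$-graded $R'$-algebra with a compatible action of $H$.

The grading is an action of the diagonalizable group scheme $D(C)=\Spec k[C]$. Thus the group scheme
\[
\G=D(C)\rtimes H
\]
acts on $S$, and $S^{\G}=R$. It is linearly reductive, since $p\nmid|H|$.

For $\gamma\ne0$ the module $S_\gamma$ is not free, so $S_\gamma S_{-\gamma}\subset\fm'$. Hence
\[
\fn=\fm'\oplus\bigoplus_{\gamma\ne0}S_\gamma
\]
is a $\G$-stable ideal with $S/\fn=k$. If $q$ is a power of $p$ that kills $C$, then $x^q\in R'$ for all $x\in S$. So $S$ is local with maximal ideal $\fn$.

\begin{theorem}\label{main.thm}
Let $R$ be a strongly $F$-regular germ, and let $S$ and $\G$ be as in {\rm(\ref{S.par})}.
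\begin{enumerate}
\item[\bf 1] $S$ is a strongly $F$-regular germ, and $\Spec S\to\Spec R$ is a $\G$-torsor over a big open subset. We have $\frk_RS=1$ and $s(S)=|\G|\,s(R)$. In particular, $|\G|\le1/s(R)$.
\item[\bf 2] For a reflexive $R$-module $N$, the following are equivalent.
\begin{enumerate}
\item[\bf a] $B\cdot N$ is $B$-free for some cover $B$;
\item[\bf b] $N$ has finite $F$-type;
\item[\bf c] $S\cdot N$ is $S$-free;
\item[\bf d] $N\in\add_RS$;
\item[\bf e] $N^{(e)}$ is Cohen--Macaulay for all $e\ge0$.
\end{enumerate}
\item[\bf 3] In the notation of Proposition~{\rm\ref{limit.prop}}, $S\cong\bigoplus_iN_i^{\oplus r_i}$ as an $R$-module, and
\[
\lim_{e\to\infty}\frac{[({}^eR)_f]}{p^{de}}=s(R)\,[S].
\]
\end{enumerate}
\end{theorem}

For the last condition in {\bf 2} we need a lemma, which will also be used in the next section.

\begin{lemma}\label{CM.lem}
Let $e_0$ be as in {\rm(\ref{facts.par})}, {\bf 4}. If $N$ is reflexive and $N^{(e_0)}$ is Cohen--Macaulay, then $N^*\in\add({}^{e_0}R)$.
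\end{lemma}

\begin{proof}
We may assume that $N$ is indecomposable. By \eqref{proj.eq} and the choice of $e_0$, the module $N\cdot{}^{e_0}R\cong{}^{e_0}(N^{(e_0)})$ has a nonzero free summand. Apply Lemma~\ref{trace.lem}, {\bf 2} to the indecomposable module $N^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
{\bf 1}. Let $\tau:S\to S_0=R'$ be the projection. Multiplication identifies $S_{-\gamma}$ with the dual of $S_\gamma$, so $\tau$ freely generates $\Hom_{R'}(S,R')$ over $S$. Also $\tau(\fn)=\fm'$ and $\tau(1)=1$. So Lemma~\ref{transform.lem} applies to $R'\subset S$. It applies to $R\subset R'$ by (\ref{etale.par}). Hence $S$ is a strongly $F$-regular germ, with
\[
s(S)=|C|\,|H|\,s(R)=|\G|\,s(R),\qquad \frk_RS=\frk_{R'}S=\frk_SS=1.
\]

Over the big open subset where all the $S_\gamma$ are invertible, $\Spec S\to\Spec R'$ is a $D(C)$-torsor. The map $\Spec R'\to\Spec R$ is an $H$-torsor over a big open subset. So the composite is a $\G$-torsor over a big open subset.

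{\bf 2}. The implication {\bf a$\Rightarrow$b} is Lemma~\ref{cover.lem}.

{\bf b$\Rightarrow$c}. The $R'$-module $R'\cdot N$ has finite $F$-type. By Lemma~\ref{simply.lem}, it is a direct sum of modules $S_\gamma$. Over $R'$, multiplication gives an isomorphism of $S$-modules $S\cdot S_\gamma\cong S$. So $S\cdot N$ is free.

{\bf c$\Rightarrow$d}. The module $N$ is a direct summand of $S\cdot N$.

{\bf d$\Rightarrow$a}. By {\bf 1}, the reflexive product over $R$ satisfies $S\cdot S\cong S\otimes_kk[\G]$, which is $S$-free. So $S\cdot N$ is a summand of a free module over the local ring $S$.

{\bf b$\Rightarrow$e}. Each $N^{(e)}$ has finite $F$-type, and so lies in $\add_RS$ by what we have shown. The ring $S$ is Cohen--Macaulay.

{\bf e$\Rightarrow$b}. By Lemma~\ref{CM.lem}, all the modules $(N^*)^{(e)}$ lie in $\add({}^{e_0}R)$. They have the same rank, so they fall into finitely many isomorphism classes.

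{\bf 3}. By {\bf 2}, the indecomposable summands of $S$ are among the $N_i$, and $N_i^*\cdot S\cong S^{r_i}$. Since $p\nmid r_i$, Lemma~\ref{trace.lem} gives
\[
\mult_{N_i}S=\frk(N_i^*\cdot S)=r_i\frk_RS=r_i.
\]
The limit formula now follows from Proposition~\ref{limit.prop}.
\end{proof}

\section{Applications}\label{appl.sec}

We begin with torsors, which are taken in the flat topology.

\begin{lemma}\label{torsor.lem}
Let $R$ be a germ and $G$ a finite group scheme over $k$. Let $P$ be a $G$-torsor over a big open subset $U$ of $\Spec R$, and put $T=\Gamma(P,\mathcal O_P)$.
\begin{enumerate}
\item[\bf 1] $T$ is a reflexive $R$-module. The torsor $P$ extends to $\Spec R$ if and only if $T$ is free.
\item[\bf 2] For a cover $B$, the pullback of $P$ extends to $\Spec B$ if and only if $B\cdot T$ is $B$-free.
\item[\bf 3] There is a cover $B$ such that $B\cdot T$ is $B$-free. If $G$ is infinitesimal, we can take $B=R^{1/q}$ for some power $q$ of $p$.
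\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1}. The map $P\to U$ is finite and locally free, so $T$ is reflexive. If $P$ extends, then the coordinate ring of the extension is a free $R$-module, and so it equals its module $T$ of sections over $U$.

Conversely, suppose that $T$ is free. The action of $G$ on $P$ induces a coaction on $T$. The resulting map $T\otimes_RT\to T\otimes_kk[G]$ is a map of free $R$-modules that is bijective over $U$. Hence it is bijective, and $\Spec T$ is a $G$-torsor over $\Spec R$.

{\bf 2}. The ring of functions on the pullback of $P$ is $B\cdot T$. Apply {\bf 1} to $B$.

{\bf 3}. The generic fiber of $P$ has a point over some finite extension of $K$. Let $B$ be the normalization of $R$ in that extension. As $P\to U$ is finite and $B$ is normal, the point extends to a section over the preimage of $U$ in $\Spec B$. So the pullback of $P$ is trivial, and $B\cdot T\cong B\otimes_kk[G]$.

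If $G$ is infinitesimal, then $P\to U$ is a universal homeomorphism. So the generic fiber has a point over $K^{1/q}$ for some $q$.
\end{proof}

\begin{theorem}\label{torsor.thm}
Let $R$ be a strongly $F$-regular germ.
\begin{enumerate}
\item[\bf 1] Let $G$ be any finite group scheme over $k$. The pullback to $S$ of any $G$-torsor over a big open subset of $\Spec R$ extends to $\Spec S$.
\item[\bf 2] The following are equivalent.
\begin{enumerate}
\item[\bf a] Every torsor under a finite group scheme over a big open subset of $\Spec R$ extends to $\Spec R$;
\item[\bf b] $R$ has no nontrivial quasi-\'etale cover, and $\Cl(R)$ is torsion-free.
\end{enumerate}
These conditions hold if $s(R)>1/2$.
\item[\bf 3] There is a strongly $F$-regular cover $R^\star$ of $R$, of degree at most $1/s(R)$, that satisfies the conditions in {\bf 2}. It is obtained by a finite sequence of covers, each of which is a torsor under a finite linearly reductive group scheme over a big open subset.
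\end{enumerate}
\end{theorem}

\begin{proof}
{\bf 1}. Let $T$ be the ring of functions on the torsor. By Lemma~\ref{torsor.lem}, {\bf 3} and Theorem~\ref{main.thm}, {\bf 2}, the $S$-module $S\cdot T$ is free. Now apply Lemma~\ref{torsor.lem}, {\bf 2}.

{\bf 2}. By construction, {\bf b} says that $\G$ is trivial. In that case $S=R$, and {\bf a} follows from {\bf 1}. If $\G$ is not trivial, then $S$ is not $R$-free, since $\frk_RS=1<|\G|=\rank_RS$. So the $\G$-torsor defined by $S$ does not extend. The last assertion follows from $|\G|\le1/s(R)$.

{\bf 3}. Put $R_0=R$, and let $R_{i+1}$ be the cover of $R_i$ given by Theorem~\ref{main.thm}. Each $R_i$ is a strongly $F$-regular germ, and $s(R_i)=s(R)\rank_RR_i\le1$. So $R_{i+1}=R_i$ for some $i$. The group scheme attached to this $R_i$ is trivial, and we take $R^\star=R_i$.
\end{proof}

For infinitesimal group schemes, $F$-purity is enough.

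\begin{corollary}
Let $R$ be an $F$-pure germ such that $\Cl(R)$ has no element of order $p$. Then every torsor under an infinitesimal group scheme over a big open subset of $\Spec R$ extends to $\Spec R$.
\end{corollary}

\begin{proof}
By Lemma~\ref{torsor.lem}, {\bf 3} and Theorem~\ref{rankone.thm}, the ring of functions on the torsor is a free $R$-module.
\end{proof}

\pp
We turn to the problem of Toda and Yasuda. For a nonzero reflexive module $M$, the ring $\End_RM$ is a \emph{noncommutative crepant resolution} if it is a Cohen--Macaulay $R$-module and has global dimension at most $d$ (the global dimension is then equal to $d$).

A complete germ $R$ is a \emph{linearly reductive quotient singularity} if $R\cong B^G$, where a finite linearly reductive group scheme $G$ acts linearly on $B=k[[x_1,\ldots,x_d]]$, and $\Spec B\to\Spec R$ is a $G$-torsor over a big open subset. Such a ring is a direct summand of $B$, and so it is strongly $F$-regular.

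\begin{theorem}\label{nccr.thm}
Let $R$ be a complete strongly $F$-regular germ. Let $S$ and $\G$ be as in Theorem~{\rm\ref{main.thm}}, and let $e_0$ be as in {\rm(\ref{facts.par})}. The following are equivalent.
\begin{enumerate}
\item[\bf 1] $R$ is a linearly reductive quotient singularity.
\item[\bf 2] $\End_R({}^eR)$ is a noncommutative crepant resolution for all large $e$.
\item[\bf 3] $\End_R({}^eR)$ is a Cohen--Macaulay $R$-module for some $e>e_0$.
\item[\bf 4] ${}^eR$ has finite $F$-type for every $e$.
\item[\bf 5] $\FL(R)$ exists and equals $[S]/|\G|$.
\item[\bf 6] $S$ is regular.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf 1$\Rightarrow$4}. Write $R=B^G$ as above. Then $B\cdot B\cong B\otimes_kk[G]$ is $B$-free, so $B$ has finite $F$-type by Lemma~\ref{cover.lem}. The module ${}^eR$ is a direct summand of ${}^eB\cong B^{p^{de}}$.

{\bf 4$\Rightarrow$5}. Here $({}^eR)_f={}^eR$, so Theorem~\ref{main.thm}, {\bf 3} gives $\FL(R)=s(R)[S]$. Taking ranks in this limit gives $1=s(R)\,|\G|$.

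{\bf 5$\Rightarrow$6}. Comparing the coefficients of $[R]$, we get $s(R)=\frk_RS/|\G|=1/|\G|$. So $s(S)=1$, and $S$ is regular.

{\bf 6$\Rightarrow$1}. The maximal ideal $\fn$ is $\G$-stable, and $\G$ is linearly reductive. So $\fn\to\fn/\fn^2$ has a $\G$-equivariant $k$-linear section. As $S$ is complete and regular, this section identifies $S$ with a power series ring on which $\G$ acts linearly. Now use Theorem~\ref{main.thm}, {\bf 1}.

Thus {\bf 1}, {\bf 4}, {\bf 5} and {\bf 6} are equivalent. We show next that they imply {\bf 2}, which is the direction treated in \cite{TY, LY}. If $d\le1$, then $R$ is regular and the assertion is clear, so let $d\ge2$.

Let $e$ be so large that every $N_i$ is a summand of $M={}^eR$. This is possible by Proposition~\ref{limit.prop}. Then $\add M=\add_RS$, by {\bf 4} and Theorem~\ref{main.thm}. The module $\Lambda=\End_RM\cong M^*\cdot M$ has finite $F$-type, so it is Cohen--Macaulay.

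The finitely generated projective right $\Lambda$-modules are the modules $\Hom_R(M,M')$ with $M'\in\add M$. A map from such a module to $\Hom_R(M,N)$ is induced by a map $M'\to N$. If $N$ is reflexive, then so is the kernel of $M'\to N$. It follows that the $d$th syzygy of any finitely generated $\Lambda$-module has the form $\Hom_R(M,N)$ with $N$ reflexive. By the depth lemma, this syzygy is Cohen--Macaulay or zero.

Since $S\in\add M$, the $S$-module $\Hom_R(S,N)$ is then Cohen--Macaulay or zero, and so it is free over the regular ring $S$. The module $N=\Hom_R(R,N)$ is a direct summand of it. Hence $N\in\add M$, and the syzygy is projective. So $\Lambda$ has global dimension at most $d$.

{\bf 2$\Rightarrow$3} is clear.

{\bf 3$\Rightarrow$4}. Put $M={}^{e_0+1}R$ and $\A=\add({}^{e_0}R)$. For $b\le e_0+1$, both $M$ and ${}^bR$ are direct summands of ${}^eR$. So
\[
\Hom_R(M,{}^bR)\cong M^*\cdot{}^bR\cong{}^b((M^*)^{(b)})
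\]
is Cohen--Macaulay, and hence so is $(M^*)^{(b)}$. Take $b=e_0$ and $b=e_0+1$, and apply Lemma~\ref{CM.lem} to $M^*$ and to $(M^*)^{(1)}$. We obtain
\[
M\in\A,\qquad M^{(1)}\in\A.
\]
The first relation shows that $\A$ is closed under Frobenius direct image. As $R\in\A$, every ${}^bR$ lies in $\A$. Since $\A\subset\add M$, the second relation shows that $\A$ is closed under $N\mapsto N^{(1)}$. This operation preserves ranks, so every object of $\A$ has finite $F$-type.
\end{proof}

\begin{remark}
In dimension two every nonzero reflexive module is Cohen--Macaulay, so condition {\bf 3} always holds. We recover the theorem of Liedtke, Martin and Matsumoto \cite{LMM} that strongly $F$-regular surface singularities are linearly reductive quotient singularities, without using the classification of their resolution graphs.
\end{remark}

\begin{example}\label{D4.ex}
Strong $F$-regularity is needed for {\bf 2$\Rightarrow$1}; compare the computations in \cite{HSY}. Let $p=2$, and let
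\[
R=k[[x,y,z]]/(z^2+xyz+x^2y+xy^2)
\]
be the rational double point of type $D_4^1$. It is $F$-pure by Fedder's criterion. It has a quasi-\'etale Galois cover of degree two \cite{Artin}, so it is not strongly $F$-regular, by (\ref{etale.par}).

There are five indecomposable reflexive modules \cite{AV}. Four have rank one and form the class group $(\mathbb Z/2)^2$, and the fifth has rank two. Let $e\ge1$. By \eqref{proj.eq}, each module $N$ of rank one satisfies $N\cdot{}^eR\cong{}^eR$. So all four occur in ${}^eR$ with the same positive multiplicity. If the fifth module never occurred, we would have $s(R)=1/4$, which is impossible. Once it occurs, it occurs for all larger $e$, by $F$-purity.

Hence, for large $e$, the class $\add({}^eR)$ contains all reflexive modules. The syzygy argument above then shows that $\End_R({}^eR)$ is a noncommutative crepant resolution.
\end{example}

\end{document}
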